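\documentclass[journal]{IEEEtran}
\usepackage{cite}
\usepackage{amsmath,amssymb}

\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\ov}{\operatorname{ov}}
\newcommand{\dv}{\operatorname{div}}

\title{Numerical Homogenization of Rough Elliptic Equations: The Cost of Locality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Known finite element spaces with first-order energy accuracy for arbitrary bounded measurable coefficients carry an overhead that is a power of $\log(1/H)$, where $H$ is the mesh size. This article determines how much of it is unavoidable. Suppose the shape functions at a node are supported on the adjacent cells, and may depend on the coefficient up to distance $R$. In dimension $d$, order $(\log(1/H)/\log(R/H))^{d-1}$ functions per node are shown to be necessary. This number is sufficient on planar Lipschitz domains. In general, it is sufficient up to an additive term of order $\log\log(1/H)$, whose average over nodes and dyadic mesh sizes is bounded. The construction treats scale as time, and truncates an energy-gain recursion by means of the strict contraction of lifted operators. Sharp local $n$-widths and the optimal super-localization radius are obtained as well.
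\end{abstract}

\begin{IEEEkeywords}
Finite preview, generalized finite elements, Kolmogorov widths, lifting, super-localization
\end{IEEEkeywords}

\section{Introduction}

Piecewise polynomial finite elements can converge arbitrarily slowly when the coefficient of an elliptic equation is merely bounded and measurable~\cite{BO}. The established remedy is to adapt the shape functions to the coefficient~\cite{BCO,HW,AHP}. The aim is to recover what linear elements deliver for smooth problems: an energy error of the order of the mesh size $H$, from a bounded number of functions per node, each supported on the adjacent cells.

This is possible for special structures, such as layered media~\cite{BCO}. For general coefficients in dimension $d\geq2$, the known methods pay a logarithmic overhead. One family keeps the supports small, and uses order $\log^{d+1}(1/H)$ functions per node~\cite{GGS,MSD}, later reduced to $\log^{d}(1/H)$~\cite{Ma}. Another keeps the number of functions, and widens the supports by the factor $\log(1/H)$~\cite{MP}. The factor $\log^{(d-1)/d}(1/H)$ is proposed in~\cite{HP}, on the basis of experiments and a conjecture in spectral geometry. Two questions arise. What are the correct exponents? And is any overhead needed at all?

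This article addresses both questions with an idea from control theory. Sun and Cantoni~\cite{SC} ask how much preview of a time-varying model is needed to secure a bound on the energy gain. They lift a Riccati recursion into blocks that contract strictly. They then restart it, finitely many blocks away, from a value that dominates the unknown exact solution. Here, time is the logarithm of inverse length scale, the model is the coefficient, and preview is the distance up to which the coefficient is consulted.

The problem is made precise in Section~\ref{ss:form}, and the answers are summarized in Section~\ref{ss:contrib}. Section~\ref{ss:related} describes the closest earlier work, and Section~\ref{ss:org} gives a guide to the proofs.

\subsection{Basic notation and problem formulation}\label{ss:form}

Logarithms are to base $2$. The open cube $x+(-r,r)^d$ is $Q(x,r)$, and $B(x,r)$ is the open Euclidean ball, with $B_r:=B(0,r)$. The $L^2$ norm over a set $D$ is $\|\cdot\|_D$, and $D$ is omitted for the whole space. Functions in $L^2(D)$ and $H^1_0(D)$ are extended by zero. If $v\in H^1(Q)$ has zero mean or zero trace on a cube $Q$ of side $s$, then
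\begin{equation}\label{eq:poinc}
\|v\|_Q\leq (s/\pi)\|\nabla v\|_Q .
\end{equation}

For a bounded operator $T$ between Hilbert spaces, the singular value $s_n(T)$ is the infimum of $\|T|_Z\|$ over closed subspaces $Z$ of codimension less than $n$. Let $\vol_n(T):=s_1(T)\cdots s_n(T)$. This is the norm of the $n$th exterior power of $T$. Thus, $\vol_n(T^*)=\vol_n(T)$, and Horn's inequality holds~\cite[Ch.~II]{GK}:
\begin{equation}\label{eq:horn}
\vol_n(TT')\leq\vol_n(T)\vol_n(T').
\end{equation}
The order on self-adjoint operators is $\preceq$. For $P\succeq0$ and $\lambda>0$, let $\rk_\lambda(P)$ be the least codimension of a closed subspace on which $\langle Pz,z\rangle\leq\lambda\|z\|^2$. It equals the number of $n$ with $s_n(P)>\lambda$, and the rank of the spectral projection of $P$ for $(\lambda,\infty)$. It is monotone in $P$, and for $\|J\|\leq1$,
\begin{equation}\label{eq:rk}
\begin{split}
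\rk_{\lambda+\lambda'}(P+P')&\leq\rk_\lambda(P)+\rk_{\lambda'}(P'),\\
\rk_\lambda(JPJ^*)&\leq\rk_\lambda(P).
\end{split}
\end{equation}

Given $f\in L^2(\Omega)$, let $u\in H^1_0(\Omega)$ be the solution of
\begin{equation}\label{eq:pde}
a(u,v):=\int_\Omega A\nabla u\cdot\nabla v=\int_\Omega fv,\quad v\in H^1_0(\Omega).
\end{equation}

\begin{assumption}\label{as:ell}
The set $\Omega\subset(0,1)^d$ is open and non-empty, $d\geq2$, and $\Lambda>1$ is fixed. The coefficient $A:\Omega\to\R^{d\times d}$ is \emph{admissible}: it is measurable, and almost everywhere
\[
(\forall\zeta\in\R^d)\quad \zeta\cdot A\zeta\geq|\zeta|^2,\quad |A\zeta|\leq\Lambda|\zeta|.
\]
\end{assumption}

Assumption~\ref{as:ell} is in force throughout. The next one is used only where stated. It holds for all planar Lipschitz domains in $(0,1)^2$.

\begin{assumption}\label{as:lip}
The dimension is $d=2$, and there exist $\rho\in(0,1]$ and $L\geq1$ with the following property. For each $y\in\Omega$, there is an $L$-bi-Lipschitz bijection $\Psi$ of $\R^2$ such that a point of $B(y,\rho)$ lies in $\Omega$ if and only if its image lies in the open upper half-plane.
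\end{assumption}

Let $1\leq\tau\leq k$ be integers, $H:=2^{-k}$, and $R:=2^\tau H$. The set of nodes is $\cN_k:=H\mathbb{Z}^d\cap[0,1]^d$. A \emph{rule with preview $\tau$} assigns to each admissible $A$, and each $x\in\cN_k$, a finite-dimensional space $V_x\subset H^1_0(\Omega)$ of functions that vanish outside $Q(x,H)$. The space $V_x$ may depend on $A$ only through its restriction to $\Omega\cap Q(x,R)$. Standard oversampling corresponds to bounded $\tau$, while $\tau=k$ allows any dependence on $A$. With $V:=\sum_xV_x$, the \emph{error} and the \emph{overhead} of the rule are
\begin{align*}
\err(A)&:=\sup_{\|f\|=1}\ \inf_{v\in V}\|\nabla(u-v)\|,\\
\ov(A)&:=H^d\sum_{x\in\cN_k}\dim V_x .
\end{align*}
By C\'ea's lemma, the Galerkin error in $V$ is at most $\Lambda\err(A)\|f\|$. The problem is to find the least overhead compatible with $\err(A)=O(H)$, uniformly over admissible $A$.

For a cube $Q$, call $v\in H^1_0(\Omega)$ \emph{harmonic in $Q$} if $a(v,v')=0$ for all $v'\in H^1_0(\Omega\cap Q)$. Let $\cH(Q)$ be the closure in $H^1(Q)$ of the restrictions of such functions, and let
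\[
\cE(Q):=\{\nabla v:v\in\cH(Q)\}\subset L^2(Q;\R^d).
\]
The sum of $\cH(Q)$ and the constants is closed in $H^1(Q)$, so $\cE(Q)$ is closed by~\eqref{eq:poinc}. Both spaces depend on $A$ only within $Q$. For $Q'\subset Q$, restriction maps $\cE(Q)$ into $\cE(Q')$ with norm at most one. Its singular values are the local $n$-widths studied by Babu\v{s}ka and Lipton~\cite{BL}. The best earlier bound known to the author is recalled for comparison, and is not used below.

\begin{theorem}[Ma~\cite{Ma}]\label{th:known}
For symmetric $A$, and $Q(x,2r)$ compactly contained in $\Omega$, the restriction $T:\cE(Q(x,2r))\to\cE(Q(x,r))$ satisfies $s_n(T)\leq C\exp(-c\,n^{1/d})$, with $C,c>0$ independent of $n$.
\end{theorem}

\subsection{Main contributions}\label{ss:contrib}

The main result, Theorem~\ref{th:main}, gives a rule with error $O(H)$ and
\[
O\big((k/\tau)^{d-1}+\log k\big),\qquad \frac k\tau=\frac{\log(1/H)}{\log(R/H)},
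\]
functions per node. It also shows that every rule needs the first term. The second term is absent under Assumption~\ref{as:lip}, and in all dimensions it is bounded on average.

For standard oversampling, the optimal overhead is therefore of order $\log^{d-1}(1/H)$, in every dimension. With $R=H^{1-\alpha}$, for any fixed $\alpha\in(0,1]$, the logarithm disappears. A bounded number of functions per node then suffices in the plane. For $d\geq3$, the overhead is bounded at most mesh sizes, and is $O(\log\log(1/H))$ at all of them. Whether this double logarithm is ever needed is not decided here.

The proof rests on Theorem~\ref{th:contr}, a strict contraction property of lifted restriction operators. It replaces the exponent $1/d$ in Theorem~\ref{th:known} by the sharp value $1/(d-1)$. A further consequence, Corollary~\ref{co:super}, is that the support width proposed in~\cite{HP} is attainable for all admissible coefficients, and is optimal under standard oversampling.

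\subsection{Related work}\label{ss:related}

Bebendorf and Hackbusch~\cite{BH}, and Babu\v{s}ka and Lipton~\cite{BL}, iterate the Caccioppoli and Poincar\'e inequalities over nested sets. Each step contracts outside an exceptional subspace, and the dimensions of these subspaces are added. The bounds in~\cite{GGS,MSD,Ma} are of this kind. The single step used below is the same. The difference is that volumes are multiplied across the steps, so the exceptional dimension is paid only once.

Gram determinants are used in a related way by Colding and Minicozzi~\cite{CM}, Li~\cite{Li}, and Li and Wang~\cite{LW}. They bound the dimension of the space of entire solutions of growth order $p$ by $Cp^{d-1}$. Theorem~\ref{th:contr} is a counterpart of that estimate for singular values between finite scales, and the use of determinants is taken from their work.

From~\cite{SC} come the lifting, the dominating initial value, and the comparison of the truncated recursion with the exact one. The contraction there is Bougerol's~\cite{Bou}, in the Riemannian metric on positive definite matrices. That theorem does not apply to the infinite-dimensional state here, and Theorem~\ref{th:contr} takes its place.

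Local spaces are joined by the partition of unity method~\cite{MB}, which is combined with super-localization in~\cite{FHKP}. In the plane, Owhadi and Zhang~\cite{OZ} obtain elements without overhead from global harmonic coordinates, under additional conditions on those coordinates. The planar argument below needs no condition beyond ellipticity. It uses generalized polynomials in the spirit of Bers~\cite{Bers}, and standard quasiconformal theory~\cite{AIM,AN}.

\subsection{Organization}\label{ss:org}

Section~\ref{s:main} constructs the rule and states Theorem~\ref{th:main}. Section~\ref{s:proof} proves it from separate results on contraction, performance, and necessity. Section~\ref{s:ex} treats the Laplacian and super-localization, and Section~\ref{s:conc} lists what remains open. The planar approximation lemma is in the Appendix.

\section{Main result}\label{s:main}

Zooming in on a point turns~\eqref{eq:pde} into a time-varying linear system. Given $x\in\R^d$, and integers $s\geq t\geq0$, let
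\[
Q_t:=Q(x,2^{-t}),\qquad \cE_t:=\cE(Q_t).
\]
Let $\Phi_{s,t}:\cE_t\to\cE_s$ be restriction, and $T_t:=\Phi_{t+1,t}$. The center $x$ is displayed only when it varies.

\begin{lemma}\label{le:sys}
Given $x\in[0,1]^d$ and $f\in L^2(\Omega)$, let $u_t\in H^1_0(\Omega\cap Q_t)$ solve~\eqref{eq:pde} with $\Omega\cap Q_t$ in place of $\Omega$. Then, $\xi_t:=\nabla(u-u_t)|_{Q_t}$ lies in $\cE_t$, and
\begin{equation}\label{eq:sys}
\xi_{t+1}=T_t\xi_t+w_t,\qquad \xi_0=0,
\end{equation}
where $w_t\in\cE_{t+1}$. Moreover,
\begin{equation}\label{eq:wbd}
\|\nabla u_t\|\leq2^{-t}\|f\|_{Q_t},\qquad \|w_t\|\leq2^{1-t}\|f\|_{Q_t}.
\end{equation}
\end{lemma}
\begin{IEEEproof}
The function $u-u_t$ is harmonic in $Q_t$, and $u_t-u_{t+1}$ is harmonic in $Q_{t+1}$. Take $w_t:=\nabla(u_t-u_{t+1})|_{Q_{t+1}}$. Since $\Omega\subset Q_0$, $u_0=u$. Testing with $u_t$ and using~\eqref{eq:poinc} gives the first bound, which implies the second.
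\end{IEEEproof}

The next lemma passes from gradients to functions, without any boundary regularity.

\begin{lemma}\label{le:W}
Each finite-rank orthogonal projection $\Pi$ in $\cE_t$ determines a space $W(\Pi)\subset\cH(Q_t)$, of dimension at most $1+\operatorname{rank}\Pi$, with the following property. For every $v\in\cH(Q_t)$ there is $v'\in W(\Pi)$ such that
\[
2^t\|v-v'\|_{Q_t}\leq\|\nabla(v-v')\|_{Q_t}\leq\|(I-\Pi)\nabla v\| .
\]
\end{lemma}
\begin{IEEEproof}
Give $\cH(Q_t)$ the equivalent inner product $\langle\nabla v,\nabla z\rangle+(\int v)(\int z)$. Let $W(\Pi)$ be the orthogonal complement of $Z:=\{z:\Pi\nabla z=0,\ \int z=0\}$. Write $v=v'+z$, with $v'\in W(\Pi)$ and $z\in Z$. Then,
$\|\nabla z\|^2=\langle\nabla v,\nabla z\rangle=\langle(I-\Pi)\nabla v,\nabla z\rangle$.
This gives the second inequality, and~\eqref{eq:poinc} gives the first.
\end{IEEEproof}

A distant source influences many nodes, so early disturbances in~\eqref{eq:sys} must be weighted accordingly. With $\theta:=2^{d+3}$, define
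\[
\cR_t(P):=I+\theta\,T_tPT_t^* .
\]
This is the filtering Riccati operator for the weighted system, in the absence of intermediate measurements. The recursion $P_{t+1}=\cR_t(P_t)$, with $P_0=0$, yields the Gramian
\begin{equation}\label{eq:P}
P_k=\sum_{t=1}^k\theta^{k-t}\Phi_{k,t}\Phi_{k,t}^* .
\end{equation}
It depends on the coefficient at distances of order one from $x$. However, $P_t\preceq\theta^tI$ for every $A$. Restarting from this bound at time $k-\tau$ gives
\begin{align}
X_k&:=\cR_{k-1}\circ\cdots\circ\cR_{k-\tau}(\theta^{k-\tau}I)\nonumber\\
&=\sum_{t=k-\tau+1}^k\!\!\theta^{k-t}\Phi_{k,t}\Phi_{k,t}^*+\theta^k\Phi_{k,k-\tau}\Phi_{k,k-\tau}^*,\label{eq:X}
\end{align}
which depends on $A$ only within $Q_{k-\tau}=Q(x,R)$.

Given $\gamma>1$ and $x\in\cN_k$, let $\Pi_x$ be the spectral projection of $X_k$ for $(\gamma^2,\infty)$. It has finite rank, because each $T_t$ is compact by Theorem~\ref{th:contr} below. Let $\varphi_x$ be the multilinear hat function of the grid $H\mathbb{Z}^d$ at $x$, and set
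\begin{equation}\label{eq:rule}
V_x:=\{\varphi_xv:v\in W(\Pi_x)\}.
\end{equation}
By the definition of $\cH(Q_k)$, $V_x\subset H^1_0(\Omega)$. Hence,~\eqref{eq:rule} is a rule with preview $\tau$.

\begin{theorem}\label{th:main}
There exists $C$, depending only on $d$ and $\Lambda$, such that for all $\gamma\geq2\theta$, all $1\leq\tau\leq k$, and all admissible $A$, the rule~\eqref{eq:rule} has the following properties:
\begin{enumerate}
\item[1)] $\err(A)\leq C\gamma H$;
\item[2)] $\dim V_x\leq C\big((k/\tau)^{d-1}+\log k\big)$ for all $x\in\cN_k$;
\item[3)] if $\alpha\in(0,1]$, and each level $k$ uses a preview $\tau\geq\alpha k$, then the resulting overheads satisfy
\[
(\forall M\geq1)\quad \frac1M\sum_{k=1}^M\ov_k(A)\leq C\alpha^{1-d};
\]
\item[4)] under Assumption~\ref{as:lip}, there exist $\gamma_1$ and $C_1$, depending only on $\Lambda,\rho,L$, such that $\gamma\geq\gamma_1$ implies $\dim V_x\leq C_1k/\tau$ for all $x\in\cN_k$.
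\end{enumerate}
Conversely:
\begin{enumerate}
\item[5)] given $E\geq1$, there exist $c>0$ and $k_0$, depending only on $d,\Lambda,\Omega,E$, such that the following holds for $k\geq k_0$. If any rule with preview $\tau$ achieves $\err(A)\leq EH$ for all smooth symmetric admissible $A$, then
\[
\ov(A_0)\geq c\,(k/\tau)^{d-1},\quad\text{where } A_0:=\tfrac{1+\Lambda}{2}I .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The upper and lower bounds have the same order for every $\tau$ under Assumption~\ref{as:lip}. In general, they have the same order whenever $(k/\tau)^{d-1}\geq\log k$. This range includes every oversampling ratio $R/H$ bounded by a fixed power of $\log(1/H)$, once $H$ is small.
\end{remark}

\begin{remark}
By part 3) and Markov's inequality, $\ov_k(A)\leq C\alpha^{1-d}/\delta$ for all but a fraction $\delta$ of the levels $k\leq M$. So in no dimension is there a coefficient that forces the overhead to tend to infinity. The exceptional levels may depend on $A$.
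\end{remark}

\begin{remark}
The spaces~\eqref{eq:rule} come from exact local spectral problems, and do not depend on $f$. The theorem bounds the size and sparsity of the coarse problem. It does not address the cost of computing the spaces, or the conditioning of a spanning set.
\end{remark}

\section{Proof of the main result}\label{s:proof}

Three results are combined. The first says that one dyadic step strictly contracts $n$-dimensional volumes once $n$ is large. Define
\[
q:=\lceil2\Lambda\rceil,\quad n_0:=d(4q)^d,\quad \ell(n):=\big\lfloor(n/n_0)^{\frac1{d-1}}\big\rfloor .
\]

\begin{theorem}\label{th:contr}
For all $x\in\R^d$, $t\geq0$, and $n,i\geq1$,
\begin{equation}\label{eq:contr}
\vol_n(T_t)\leq2^{-n\ell(n)/2},\qquad s_n(\Phi_{t+i,t})^2\leq2^{-i\ell(n)} .
\end{equation}
\end{theorem}

The second converts an energy-gain bound at each node into a global error bound.

\begin{theorem}\label{th:perf}
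Given $\gamma\geq1$, suppose that for each $x\in\cN_k$, $\Pi_x$ is a finite-rank orthogonal projection in $\cE_k$ with
\begin{equation}\label{eq:gain}
(I-\Pi_x)P_k(I-\Pi_x)\preceq\gamma^2I .
\end{equation}
Then, the spaces~\eqref{eq:rule} satisfy $\err(A)\leq C\gamma H$, where $C$ depends only on $d$.
\end{theorem}

The third applies to all rules and all tolerances.

\begin{theorem}\label{th:low}
There exists $c>0$, depending only on $d,\Lambda,\Omega$, with the following property. Suppose a rule with preview $\tau$ achieves $\err(A)\leq\varepsilon<1$ for all smooth symmetric admissible $A$. Then,
\begin{equation}\label{eq:low1}
H^d+\ov(A_0)\geq c\,(H/\varepsilon)^d,
\end{equation}
and if $R\leq c$, then also
\begin{equation}\label{eq:low2}
1+\ov(A_0)\geq c\,\big(\log(1/\varepsilon)/\tau\big)^{d-1}.
\end{equation}
\end{theorem}

These are proved in Sections~\ref{ss:contr},~\ref{ss:perf}, and~\ref{ss:low}. Section~\ref{ss:count} counts the large eigenvalues of $P_k$, and Section~\ref{ss:end} assembles the parts.

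\subsection{Contraction of lifted restriction operators}\label{ss:contr}

The radial evolution is lifted into shells. Their thickness is chosen so that each one contracts strictly in at least half of the $n$ directions under consideration.

\begin{IEEEproof}[Proof of Theorem~\ref{th:contr}]
Let $\ell:=\ell(n)$. There is nothing to prove if $\ell=0$. Otherwise, put $h:=2^{-t-1}/\ell$. Then, $T_t$ is the product of the $\ell$ restrictions
\[
S_j:\cE(Q(x,(j+1)h))\to\cE(Q(x,jh)),\quad \ell\leq j<2\ell .
\]
Fix $j$, and call the two cubes $Q^+\supset Q^-$. Define
\[
\eta(y):=\min\{1,\max\{0,\,j+1-|y-x|_\infty/h\}\}.
\]
If $v\in H^1_0(\Omega)$ is harmonic in $Q^+$, then $\eta^2v\in H^1_0(\Omega\cap Q^+)$. From $a(v,\eta^2v)=0$, it follows that $\|\eta\nabla v\|^2\leq2\Lambda\|\eta\nabla v\|\,\|v\nabla\eta\|$. Hence,
\begin{equation}\label{eq:cacc}
\|\nabla v\|_{Q^-}\leq(2\Lambda/h)\|v\|_{Q^+\setminus Q^-},
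\end{equation}
and this extends to all $v\in\cH(Q^+)$ by continuity.

The shell $Q^+\setminus Q^-$ is tiled by cubes of side $h/q$. Their number is
\[
(2q)^d\big((j+1)^d-j^d\big)\leq(2q)^dd(2\ell)^{d-1}=\tfrac12n_0\ell^{d-1}\leq\tfrac n2 .
\]
If $v$ has zero mean on each of them, then~\eqref{eq:cacc} and~\eqref{eq:poinc} give
\[
\|\nabla v\|_{Q^-}\leq\frac{2\Lambda}{\pi q}\|\nabla v\|_{Q^+}\leq\frac12\|\nabla v\|_{Q^+}.
\]
The gradients of such $v$ form a subspace of $\cE(Q^+)$ of codimension at most $n/2$. So at most $n/2$ singular values of $S_j$ exceed $1/2$, and none exceeds $1$. Therefore, $\vol_n(S_j)\leq2^{-n/2}$, and~\eqref{eq:horn} yields the first bound in~\eqref{eq:contr}. The second follows from $s_n^n\leq\vol_n$, and~\eqref{eq:horn} applied to $T_{t+i-1}\cdots T_t$.
\end{IEEEproof}

\subsection{From energy gain to approximation error}\label{ss:perf}

The hat functions sum to one on $\Omega$. They satisfy $0\leq\varphi_x\leq1$ and $|\nabla\varphi_x|\leq\sqrt d/H$, and at most $2^d$ are non-zero at any point. So, given $v_x\in H^1(Q_k(x))$, and with $e_x:=u-v_x$ on $Q_k(x)$,
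\begin{multline}\label{eq:glue}
\Big\|\nabla\Big(u-\sum_x\varphi_xv_x\Big)\Big\|^2\\
\leq2^{d+1}\sum_x\Big(\|\nabla e_x\|_{Q_k(x)}^2+\frac d{H^2}\|e_x\|_{Q_k(x)}^2\Big).
\end{multline}

\begin{IEEEproof}[Proof of Theorem~\ref{th:perf}]
Fix a node. The row operator $\mathcal{L}$ with entries $\theta^{(k-t)/2}\Phi_{k,t}$, $1\leq t\leq k$, satisfies $\mathcal{L}\mathcal{L}^*=P_k$. Thus, $\|(I-\Pi_x)\mathcal{L}\|\leq\gamma$ by~\eqref{eq:gain}. Since $\xi_k=\sum_{t=0}^{k-1}\Phi_{k,t+1}w_t$, it follows from~\eqref{eq:wbd} that
\begin{align*}
\|(I-\Pi_x)\xi_k\|^2&\leq\gamma^2\sum_{t=0}^{k-1}\theta^{t+1-k}\|w_t\|^2\\
&\leq4\theta\gamma^2H^2\sum_{i=1}^k(4/\theta)^i\|f\|^2_{Q(x,2^iH)} .
\end{align*}
A point lies in $Q(x,2^iH)$ for at most $2^{d(i+1)}$ nodes $x$. As $2^{d+2}/\theta=1/2$, summation over the nodes gives
\begin{equation}\label{eq:sum}
\sum_x\|(I-\Pi_x)\xi_k\|^2\leq\theta^2\gamma^2H^2\|f\|^2 .
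\end{equation}
Likewise, $\sum_x\|\nabla u_k\|^2\leq2^dH^2\|f\|^2$.

Let $v_x\in W(\Pi_x)$ be the approximation of $(u-u_k)|_{Q_k}$ from Lemma~\ref{le:W}. By that lemma, and~\eqref{eq:poinc} for $u_k$, both $\|\nabla e_x\|_{Q_k}$ and $H^{-1}\|e_x\|_{Q_k}$ are at most $\|\nabla u_k\|+\|(I-\Pi_x)\xi_k\|$. Now~\eqref{eq:glue} and~\eqref{eq:sum} give the claim.
\end{IEEEproof}

\subsection{Large eigenvalues of the Gramian}\label{ss:count}

Let $m_k(x):=\rk_2(P_k(x))$.

\begin{lemma}\label{le:worst}
For all $x\in\R^d$ and $k\geq1$,
\[
m_k(x)\leq n_0(2d+7)^{d-1}(1+\log k).
\]
\end{lemma}
\begin{IEEEproof}
Write $G_i:=\Phi_{k,k-i}\Phi_{k,k-i}^*$, so that $P_k=I+\sum_{i=1}^{k-1}\theta^iG_i$. Restrictions have norm at most one, whereby $G_{i+1}\preceq G_i$. Split the sum into groups $b\leq i<2b$, with $b=1,2,4,\ldots$ and $b<k$. There are at most $1+\log k$ groups, and the sum over each is $\preceq\theta^{2b}G_b$. For $n:=n_0(2d+7)^{d-1}$, Theorem~\ref{th:contr} gives
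\[
s_n(\theta^{2b}G_b)\leq2^{b(2d+6)-b(2d+7)}=2^{-b}.
\]
Since $\sum_b2^{-b}<1$, the result follows from~\eqref{eq:rk}.
\end{IEEEproof}

The average over $k$ is controlled by a dissipation inequality.

\begin{lemma}\label{le:diss}
For all $x\in\R^d$ and $M\geq1$,
\[
\sum_{k=1}^Mm_k(x)\leq n_0(d+5)^dM .
\]
\end{lemma}
\begin{IEEEproof}
Define the storage function
\[
\Sigma_t:=\sum_{i\geq1}\log\max\{1,s_i(P_t)/2\}\geq0 .
\]
Then, $\Sigma_0=0$, and $\log\vol_m(P_t)\leq m+\Sigma_t$ for every $m\geq1$. Let $Y:=\theta T_tP_tT_t^*$, which is compact, and $m:=m_{t+1}(x)=\rk_1(Y)$. For $i\leq m$, $s_i(P_{t+1})/2=(1+s_i(Y))/2\leq s_i(Y)$. By~\eqref{eq:horn} and~\eqref{eq:contr},
\[
\Sigma_{t+1}\leq\log\vol_m(Y)\leq\Sigma_t+m\big(d+4-\ell(m)\big).
\]
The outer inequality also holds when $m=0$. If $m\geq n_0(d+5)^{d-1}$, the last term is at most $-m$. Otherwise, it is at most $(d+5)m-m\leq n_0(d+5)^d-m$. In both cases,
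\[
\Sigma_{t+1}-\Sigma_t\leq n_0(d+5)^d-m_{t+1}(x).
\]
Summing over $0\leq t<M$ completes the proof.
\end{IEEEproof}

The nodes change with $k$, so nearby centers must be compared.

\begin{lemma}\label{le:avg}
With $\lambda:=1+\theta+2\theta^2$, for all $M\geq1$,
\[
\sum_{k=1}^M2^{-kd}\sum_{x\in\cN_k}\rk_\lambda(P_k(x))\leq2^dn_0(d+5)^dM .
\]
\end{lemma}
\begin{IEEEproof}
The term $k=1$ vanishes, as $P_1=I$. Let $k\geq2$ and $|x'-x|_\infty\leq2^{-k}$. For $t\leq k-2$,
\[
Q_k(x)\subset Q_{k-1}(x')\subset Q_{t+1}(x')\subset Q_t(x).
\]
Thus, $\Phi_{k,t}(x)=J\,\Phi_{k-1,t+1}(x')J_t$, where $J$ and $J_t$ are restrictions, and $J$ does not depend on $t$. From~\eqref{eq:P},
\[
P_k(x)\preceq(1+\theta)I+\theta^2JP_{k-1}(x')J^* .
\]
So $\rk_\lambda(P_k(x))\leq m_{k-1}(x')$ by~\eqref{eq:rk}. Average this over the $2^{(M-k)d}$ points $x'\in2^{-M}\mathbb{Z}^d$ in $x+[0,2^{-k})^d$. These cells are disjoint subsets of $[0,2)^d$, whereby
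\[
2^{-kd}\sum_{x\in\cN_k}\rk_\lambda(P_k(x))\leq2^{-Md}\sum_{x'}m_{k-1}(x'),
\]
with $x'$ ranging over the $2^{(M+1)d}$ grid points in $[0,2)^d$. Sum over $k$, and apply Lemma~\ref{le:diss} at each $x'$.
\end{IEEEproof}

In the plane, a single subspace serves all scales.

\begin{lemma}\label{le:plane}
Under Assumption~\ref{as:lip}, there exist $\lambda_1$ and $n_1$, depending only on $\Lambda,\rho,L$, such that $\rk_{\lambda_1}(P_k(x))\leq n_1$ for all $x$ and $k$.
\end{lemma}
\begin{IEEEproof}
If $Q_k\cap\Omega$ is empty, then $\cE_k=\{0\}$. Otherwise, pick $y\in Q_k\cap\Omega$, and the corresponding $\Psi$. Transport $A$ from $\Omega\cap B(y,\rho)$ by the change of variables $\Psi$. Extend it to the mirror image of $\Psi(\Omega\cap B(y,\rho))$ by reflection in the horizontal axis, and by $I$ elsewhere. The resulting $\tilde A$ has ellipticity bounds that depend only on $\Lambda$ and $L$. Apply Lemma~\ref{le:qc} in the Appendix to $\tilde A$, with center $\Psi(y)$, $r:=3LH$, and $n:=\lceil3K\rceil$. This gives a space $\mathcal{G}$ of dimension at most $2n$. Let
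\[
F:=\{1_\Omega\nabla(g\circ\Psi)|_{Q_k}:g\in\mathcal{G}\}\subset L^2(Q_k;\R^2).
\]
It is claimed that for $1\leq t\leq k$ and $\xi\in\cE_t$,
\begin{equation}\label{eq:dist}
\operatorname{dist}(\Phi_{k,t}\xi,F)\leq C\,8^{t-k}\|\xi\|,
\end{equation}
with $C$ depending only on $\Lambda,\rho,L$.

Put $r':=\rho2^{-t-1}/L$. If $r'<r$, then $k-t$ is bounded, and~\eqref{eq:dist} is immediate. So let $r'\geq r$, and $D:=B(\Psi(y),r')$. Then, $t<k$, and
\[
\Psi^{-1}(D)\subset Q_t\cap B(y,\rho),\qquad \Psi(Q_k)\subset B(\Psi(y),r).
\]
By density, take $\xi=\nabla v|_{Q_t}$, with $v\in H^1_0(\Omega)$ harmonic in $Q_t$. In the upper part $D^+$ of $D$, the function $v\circ\Psi^{-1}$ solves the equation with coefficient $\tilde A$, and it has zero trace on the axis. The center of $D$ is above the axis, so the mirror image of the lower part of $D$ lies in $D^+$. The odd extension $\tilde v$ is therefore defined on $D$, with $\|\nabla\tilde v\|_D\leq C\|\xi\|$. It is a solution in $D$, because a test function minus its reflection restricts to an element of $H^1_0(D^+)$. Lemma~\ref{le:qc} applied to $\tilde v$, with $n/K\geq3$, gives~\eqref{eq:dist} after changing variables back.

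For $z\in\cE_k$ orthogonal to $F$,~\eqref{eq:dist} implies $\|\Phi_{k,t}^*z\|\leq C8^{t-k}\|z\|$. Since $\theta=32$, it follows from~\eqref{eq:P} that $\langle P_kz,z\rangle\leq2C^2\|z\|^2$. Take $\lambda_1:=2C^2$ and $n_1:=2n$.
\end{IEEEproof}

\subsection{Necessity of the overhead}\label{ss:low}

The coefficient is modified just beyond the preview distance, so that the solution contains a harmonic polynomial that the local spaces miss.

Let $\cP_p$ be the space of polynomials $h$ of degree at most $p$ with $\Delta h=0$ and $h(0)=0$. Every polynomial in $d-1$ variables is the trace of a harmonic polynomial of the same degree. Hence,
\begin{equation}\label{eq:dimP}
\dim\cP_p\geq p^{d-1}/(d-1)! .
\end{equation}
The gradients of the homogeneous parts of $h\in\cP_p$ are orthogonal on balls centered at the origin. Therefore,
\begin{equation}\label{eq:hom}
\|\nabla h\|_{B_r}\geq(r/r')^{p-1+d/2}\|\nabla h\|_{B_{r'}},\quad r\leq r'.
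\end{equation}

\begin{lemma}\label{le:plant}
There exists $b\in(0,1)$, depending only on $d$ and $\Lambda$, with the following property. For all $p\geq1$, and $h\in\cP_p$ with $\|\nabla h\|_{B_1}=b^p$, there exist $\psi\in C_c^\infty(Q(0,4))$ and a smooth symmetric $A_h$ on $\R^d$ such that:
\begin{enumerate}
\item[a)] $\psi=h$ on $Q(0,2)$;
\item[b)] $I\preceq A_h\preceq\Lambda I$, and $A_h-A_0$ has compact support in $Q(0,4)\setminus Q(0,2)$;
\item[c)] $\dv A_h(\mathbf{e}_1+\nabla\psi)=0$, where $\mathbf{e}_1$ is the first unit vector.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
Fix $\chi\in C_c^\infty(Q(0,4))$ equal to one on $Q(0,2)$, and let $\psi:=\chi h$. With $h_j$ the homogeneous part of degree $j$, define the skew-symmetric matrix field
\[
U(z):=\sum_{j=1}^p\frac{\nabla h_j(z)\,z^\top-z\,\nabla h_j(z)^\top}{j+d-2}.
\]
By Euler's identity and $\Delta h_j=0$, its row-wise divergence is $\nabla h$. By skew-symmetry, $\sigma:=\mathbf{e}_1+\dv(\chi U)$ is divergence free. Put $g:=\mathbf{e}_1+\nabla\psi$, and
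\[
e:=\sigma-g=(U-hI)\nabla\chi .
\]
Since $\|\nabla h_j\|_{B_1}\leq b^p$, homogeneity and the mean value property bound $h$, $\nabla h$, and $U$ on $Q(0,4)$ by $(C_db)^p$, where $C_d$ depends only on $d$. So for small $b$, $|g|\geq1/2$ and $3|e|/|g|\leq(\Lambda-1)/(\Lambda+1)$. Set
\[
A_h:=\frac{1+\Lambda}2\Big(I+\frac{eg^\top+ge^\top}{|g|^2}-\frac{(e\cdot g)\,gg^\top}{|g|^4}\Big).
\]
Then, b) holds, and $A_hg=A_0\sigma$ gives c).
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{th:low}]
Fix a cube $\Omega_0$, of half-side $r_0$, with closure in $\Omega$. Constants may depend on $d,\Lambda,\Omega$. Let $V_x^0$ be the spaces assigned to $A_0$, and $N:=\sum_x\dim V^0_x$.

The bound~\eqref{eq:low1} is the usual width estimate; cf.~\cite{Mel}. On the span of the first $N+1$ Dirichlet eigenfunctions of the Laplacian in $\Omega_0$, $\|\nabla f\|\leq C(N+1)^{1/d}\|f\|$. Choose $f$ in this span, with $\|f\|=1$, such that the solution for $A_0$ has $\nabla u$ orthogonal to all $\nabla V_x^0$. Then, $\|\nabla u\|\leq\varepsilon$, and $1=a(u,f)\leq C\varepsilon(N+1)^{1/d}$. This gives~\eqref{eq:low1}.

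Now suppose $R\leq r_0/16$. For a node $y$, only the nodes $x$ with $|x-y|_\infty\leq H$ contribute to $V$ on $Q(y,H)$. Let $F_y$ be the span of the restrictions to $Q(y,H)$ of the corresponding $\nabla V^0_x$. Then, $\sum_y\dim F_y\leq3^dN$. So in one of the $(8R/H)^d$ cosets of $8R\mathbb{Z}^d$ in $H\mathbb{Z}^d$, the sum of $\dim F_y$ over the nodes is at most $3^d\ov(A_0)(8R)^{-d}$. This coset has at least $(r_0/8R)^d$ points $y$ with $Q(y,4R)\subset\Omega_0$, and these cubes are disjoint. At least half of those points satisfy
\[
\dim F_y\leq2(3/r_0)^d\ov(A_0).
\]
Call the set of such points $\mathcal{Y}$. By~\eqref{eq:dimP}, there is an integer
\begin{equation}\label{eq:p}
1\leq p\leq C\big(1+\ov(A_0)\big)^{1/(d-1)}
\end{equation}
with $\dim\cP_p>\dim F_y$ for all $y\in\mathcal{Y}$.

For $y\in\mathcal{Y}$, choose $h_y\in\cP_p$ with $\|\nabla h_y\|_{B_1}=b^p$, such that $g_y:=(\nabla h_y)((\cdot-y)/R)$ is orthogonal to $F_y$ in $L^2(Q(y,H))$. Choose its sign so that $\langle g_y,\mathbf{e}_1\rangle\geq0$ there. By~\eqref{eq:hom},
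\begin{equation}\label{eq:miss}
\begin{split}
\operatorname{dist}(\mathbf{e}_1+g_y,F_y)^2&\geq\|g_y\|^2_{Q(y,H)}\\
&\geq R^db^{2p}2^{-\tau(2p-2+d)}.
\end{split}
\end{equation}

Let $\psi_y$ and $A_{h_y}$ be given by Lemma~\ref{le:plant}. Define $A:=A_{h_y}((\cdot-y)/R)$ on $Q(y,4R)$ for $y\in\mathcal{Y}$, and $A:=A_0$ elsewhere. Fix $\bar u\in C_c^\infty(\Omega)$ with $\nabla\bar u=\mathbf{e}_1$ on $\Omega_0$. Then,
\[
u:=\bar u+\sum_{y\in\mathcal{Y}}R\,\psi_y((\cdot-y)/R)
\]
solves~\eqref{eq:pde} for this $A$, with the fixed source $f:=-\dv A_0\nabla\bar u$. On $Q(y,H)$, $\nabla u=\mathbf{e}_1+g_y$. Since $A=A_0$ on $Q(y,2R)$, the rule assigns $V_x=V_x^0$ whenever $|x-y|_\infty\leq H$. Summing~\eqref{eq:miss} over $\mathcal{Y}$ yields
\[
\varepsilon^2\|f\|^2\geq\tfrac12(r_0/8)^db^{2p}2^{-\tau(2p-2+d)} .
\]
As $p,\tau\geq1$, this implies $\log(1/\varepsilon)\leq Cp\tau$. With~\eqref{eq:p}, the bound~\eqref{eq:low2} follows.
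\end{IEEEproof}

\subsection{Proof of Theorem~\ref{th:main}}\label{ss:end}

It remains to compare the finite-preview recursion with the exact one.

\begin{lemma}\label{le:comp}
For all $x\in\R^d$, $1\leq\tau\leq k$, and $\gamma>1$, it holds that $P_k\preceq X_k$, and
\[
\rk_{\gamma^2}(X_k)\leq\rk_{\gamma^2-1}(P_k)+n_0\lceil(d+3)k/\tau\rceil^{d-1}.
\]
\end{lemma}
\begin{IEEEproof}
Each $\cR_t$ is monotone, and $P_{k-\tau}\preceq\theta^{k-\tau}I$. So $P_k\preceq X_k$. By~\eqref{eq:P} and~\eqref{eq:X}, $X_k\preceq P_k+Y$, with $Y:=\theta^k\Phi_{k,k-\tau}\Phi_{k,k-\tau}^*$. For $n:=n_0\lceil(d+3)k/\tau\rceil^{d-1}$, Theorem~\ref{th:contr} gives $s_n(Y)\leq2^{(d+3)k-\tau\ell(n)}\leq1$. Now apply~\eqref{eq:rk}.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{th:main}]
Since $P_k\preceq X_k$, the spectral projections $\Pi_x$ of $X_k$ satisfy~\eqref{eq:gain}. Part 1) follows by Theorem~\ref{th:perf}. By Lemmas~\ref{le:W} and~\ref{le:comp},
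\begin{equation}\label{eq:dimV}
\dim V_x\leq C(k/\tau)^{d-1}+\rk_{\gamma^2-1}(P_k(x)).
\end{equation}
For $\gamma\geq2\theta$, $\gamma^2-1\geq1+\theta+2\theta^2\geq2$. So~\eqref{eq:dimV} and Lemma~\ref{le:worst} give part 2). Since $H^d|\cN_k|\leq2^d$,~\eqref{eq:dimV} and Lemma~\ref{le:avg} give part 3). With $\gamma_1^2:=\lambda_1+1$,~\eqref{eq:dimV} and Lemma~\ref{le:plane} give part 4).

For part 5), apply Theorem~\ref{th:low} with $\varepsilon=EH$. For large $k$, $\log(1/\varepsilon)\geq k/2$, and~\eqref{eq:low1} bounds $\ov(A_0)$ below by a positive constant. If $R\leq c$, the claim then follows from~\eqref{eq:low2}. If $R>c$, then $k-\tau$ is bounded, and so is $k/\tau$. In that case, the constant lower bound suffices.
\end{IEEEproof}

\section{Examples}\label{s:ex}

The Laplacian shows that Theorem~\ref{th:contr} is sharp, in its dependence on both $n$ and $i$. Let $A=I$, and let $Q_t$ have closure in $\Omega$. Then, $\cH(Q_t)$ contains the translates of $\cP_p$. Since $B(x,r)\subset Q(x,r)\subset B(x,\sqrt d\,r)$,~\eqref{eq:hom} gives
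\[
s_n(\Phi_{t+i,t})\geq(2^i\sqrt d)^{-(p-1+d/2)},\quad n\leq\dim\cP_p .
\]
With~\eqref{eq:dimP} and~\eqref{eq:contr}, it follows that $-\log s_n(\Phi_{t+i,t})$ is of exact order $i\,n^{1/(d-1)}$ for $n\geq n_0$. Rough coefficients can thus worsen only the constant in the exponent.

Next, consider sources $f$ that vanish on $Q_t$, for any admissible $A$. Then, $\nabla u|_{Q_{t+1}}=T_t(\nabla u|_{Q_t})$, and $\|\nabla u\|\leq\|f\|$. By~\eqref{eq:contr}, this off-diagonal block of the solution operator is within $\varepsilon$ of an operator of rank $O(\log^{d-1}(1/\varepsilon))$. The corresponding exponents are $d+1$ in~\cite{BH}, and $d$ in~\cite{Ma}.

Finally, the overhead can be moved from the dimension into the supports.

\begin{corollary}\label{co:super}
For $0<\varepsilon\leq H$, there is a rule with preview $1$ such that $\err(A)\leq C\varepsilon$, and
\[
\dim V_x\leq C\big((H/\varepsilon)^d+\log^{d-1}(1/\varepsilon)\big),
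\]
where $C$ depends only on $d$ and $\Lambda$. As $\varepsilon\to0$, error $O(\varepsilon)$ and total dimension $\sum_x\dim V_x=O(\varepsilon^{-d})$ are therefore attained, uniformly in $A$, with supports of width
\[
H\asymp\varepsilon\log^{(d-1)/d}(1/\varepsilon).
\]
No rule with bounded preview attains both with $H$ of smaller order.
\end{corollary}
\begin{IEEEproof}
Fix a node, and divide $Q_{k-1}$ into $\lceil4H/\varepsilon\rceil^d$ congruent cubes. Let $u'$ be defined like $u_{k-1}$, with $f$ replaced by its means on these cubes. As $f$ varies, $u'$ ranges over a space $W'$ of dimension at most $\lceil4H/\varepsilon\rceil^d$. Testing with $u_{k-1}-u'$, and using~\eqref{eq:poinc} on each small cube, gives
\[
\frac1{2H}\|u_{k-1}-u'\|\leq\|\nabla(u_{k-1}-u')\|\leq\varepsilon\|f\|_{Q_{k-1}} .
\]
Let $\Pi$ be the spectral projection of $T_{k-1}T_{k-1}^*$ for $(\varepsilon^2,\infty)$. Its rank is $O(\log^{d-1}(1/\varepsilon))$ by~\eqref{eq:contr}. Lemma~\ref{le:W} approximates $(u-u_{k-1})|_{Q_k}$ from $W(\Pi)$, with gradient error at most
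\[
\varepsilon\|\xi_{k-1}\|\leq\varepsilon\big(\|\nabla u\|_{Q_{k-1}}+\|f\|_{Q_{k-1}}\big).
\]
Take $V_x:=\varphi_x(W'|_{Q_k}+W(\Pi))$. The cubes $Q_{k-1}(x)$ overlap at most $4^d$ times, so~\eqref{eq:glue} gives the error bound.

For the last claim, total dimension $O(\varepsilon^{-d})$ means $\ov(A_0)=O((H/\varepsilon)^d)$. For bounded $\tau$, and small $H$ and $\varepsilon$,~\eqref{eq:low2} then forces $(H/\varepsilon)^d\geq c\log^{d-1}(1/\varepsilon)$.
\end{IEEEproof}

The decay rate predicted in~\cite{HP} also follows. Divide $Q_{t+1}$ into $m^d$ congruent cells, with $m\geq2$. Let $\Pi$ project onto the leading $m^d-2$ left singular vectors of $T_t$. Some piecewise constant $g$, with $\|g\|=1$, is $L^2$-orthogonal to $W(\Pi)$. By Lemma~\ref{le:W} and~\eqref{eq:contr}, for all $v\in\cH(Q_t)$,
\[
\Big|\int_{Q_{t+1}}gv\Big|\leq C2^{-t}\exp\big(-c\,m^{d/(d-1)}\big)\|\nabla v\|_{Q_t}.
\]
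The separate Riesz stability assumption in~\cite{HP}, on a basis with exactly one function per cell, is not proved here. Corollary~\ref{co:super} does not need it.

\section{Conclusion}\label{s:conc}

The logarithmic overhead in numerical homogenization is the price of computing the shape functions from local data. With standard oversampling, its exact order is $\log^{d-1}(1/H)$ in the number of functions, or $\log^{(d-1)/d}(1/H)$ in the width of the supports. Local support by itself costs only a constant factor on planar Lipschitz domains, and at most $\log\log(1/H)$ in general. The upper bounds come from an energy-gain recursion across scales, the strict contraction of its lifted steps, and a restart from a dominating value.

For $d\geq3$, it remains open whether the double logarithm can occur at the exceptional mesh sizes. The planar proof counts zeros of quasiregular maps, and does not extend to higher dimensions. It would also be useful to analyze the fully discrete construction, and to find the best dependence of the constants on the contrast $\Lambda$.

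\appendix

\begin{lemma}\label{le:qc}
Let $\tilde A$ be measurable on $\R^2$, equal to $I$ outside a bounded set, with $\zeta\cdot\tilde A\zeta\geq|\zeta|^2/\Lambda'$ and $|\tilde A\zeta|\leq\Lambda'|\zeta|$. There exists $K\geq1$, depending only on $\Lambda'$, with the following property. For all $n\geq1$ and $r>0$, there is a space $\mathcal{G}\subset H^1_{\mathrm{loc}}(\R^2)$, of dimension at most $2n$, such that
\[
\inf_{g\in\mathcal{G}}\|\nabla(v-g)\|_{B_r}\leq C(r/r')^{n/K}\|\nabla v\|_{B_{r'}}
\]
for all $r'\geq r$, and all $v\in H^1(B_{r'})$ with $\dv\tilde A\nabla v=0$. Here, $C$ depends only on $\Lambda'$ and $n$.
\end{lemma}

\begin{IEEEproof}
Identify $\R^2$ with $\mathbb{C}$. The following standard facts are used; see~\cite[Chs.~3--5 and 16]{AIM}, and~\cite{AN} for non-symmetric coefficients.

(i) There are measurable $\mu,\nu$, vanishing where $\tilde A=I$, with $|\mu|+|\nu|\leq\kappa<1$ and $\kappa$ depending only on $\Lambda'$, such that the solutions $v$ in a disc are exactly the real parts of the $H^1_{\mathrm{loc}}$ solutions of
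\begin{equation}\label{eq:belt}
F_{\bar z}=\mu F_z+\nu\overline{F_z}.
\end{equation}
Such $F$ are continuous, and the oscillation of $F$ on $B_{r'/2}$ is at most $C\|\nabla v\|_{B_{r'}}$.

(ii) With $K:=(1+\kappa)/(1-\kappa)$, each solution of~\eqref{eq:belt}, in a disc or in the plane, factors as $h\circ\chi$. Here, $h$ is holomorphic, and $\chi$ is an orientation-preserving $K$-quasiconformal homeomorphism of $\mathbb{C}$ with $\chi(0)=0$.

(iii) Such $\chi$ satisfy $|\chi(z)|\leq C_2(|z|/|z'|)^{1/K}|\chi(z')|$ for $0<|z|\leq|z'|$, where $C_2\geq1$ depends only on $K$.

\emph{Generalized polynomials.} Let $\mathcal{C}$ and $\mathcal{S}$ be the Cauchy and Beurling transforms. Let $h_0$ be a complex polynomial of degree less than $n$. Since $\mathcal{S}$ is an isometry of $L^2(\mathbb{C})$, the equation
\[
\omega=\mu(h_0'+\mathcal{S}\omega)+\nu\overline{(h_0'+\mathcal{S}\omega)}
\]
has a unique solution $\omega\in L^2(\mathbb{C})$. It has compact support, and is real-linear in $h_0$. Then, $G:=h_0+\mathcal{C}\omega$ solves~\eqref{eq:belt} in the plane, and $G=h_0+O(1/z)$ at infinity. If $h_0$ is constant, then $G=h_0$. Otherwise, $G$ is proper, so in $G=h\circ\chi$ the entire function $h$ is a polynomial. Comparing winding numbers at infinity gives $\deg h=\deg h_0$. Hence, $G$ has at most $n-1$ zeros when $h_0\neq0$.

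Let $\mathcal{G}$ be the space of real parts of these $G$. Fix distinct points $z_1,\ldots,z_n\in B_r$. The real-linear map $h_0\mapsto(G(z_j))_j\in\mathbb{C}^n$ is injective, and therefore bijective.

\emph{Stability of interpolation.} Let $\epsilon:=C_2(4r/r')^{1/K}$. If $\epsilon\geq1/4$, then $g=0$ suffices, so assume $\epsilon<1/4$. Then, $2r<r'/2$. Scale each map $\chi$ below so that its least modulus on $|z|=r'/2$ is one. By (iii),
\begin{equation}\label{eq:discs}
B_1\subset\chi(B_{r'/2})\subset B_{C_2},\qquad \chi(B_{2r})\subset B_\epsilon .
\end{equation}
Let $F$ solve~\eqref{eq:belt} with real part $v$. Since $\mathcal{G}$ contains the constants, assume $F(0)=0$. By (i),
\[
\beta:=\sup_{B_{r'/2}}|F|\leq C\|\nabla v\|_{B_{r'}}.
\]
Let $G$ agree with $F$ at $z_1,\ldots,z_n$. It is claimed that
\begin{equation}\label{eq:stab}
\sup_{B_{r'/2}}|G|\leq C\beta .
\end{equation}
Assume $G\neq0$, and write $G=h\circ\chi$. As $h$ has at most $n-1$ roots, some $s\in[1/4,3/4]$ differs from the modulus of each root by at least $1/(4n)$. For a root $\zeta_0$, $|\zeta|=s$, and $|\zeta'|\leq C_2$,
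\[
|\zeta'-\zeta_0|\leq\big(1+4n(C_2+1)\big)|\zeta-\zeta_0| .
\]
So $\sup_{B_{r'/2}}|G|\leq C\min_\Gamma|G|$, where $\Gamma:=\chi^{-1}(\partial B_s)$. By~\eqref{eq:discs}, this Jordan curve lies in $B_{r'/2}$ and surrounds $B_r$.

Suppose $\min_\Gamma|G|>\beta$. Then, $G-F$ does not vanish on $\Gamma$, and has the same winding number along it as $G$, which is at most $n-1$. But $G-F$ solves~\eqref{eq:belt}, and has $n$ zeros inside $\Gamma$. By (ii) and the argument principle, its winding number is at least $n$. This contradiction proves~\eqref{eq:stab}.

\emph{Decay of the remainder.} Write $F-G=\tilde h\circ\tilde\chi$ as in (ii). By~\eqref{eq:discs} and~\eqref{eq:stab}, $|\tilde h|\leq C\beta$ on $B_1$, and $\tilde h$ has $n$ distinct zeros in $B_\epsilon$. Dividing by the corresponding Blaschke factors, and using the maximum principle, gives
\[
\sup_{B_{2r}}|F-G|\leq C\beta\Big(\frac{2\epsilon}{1-\epsilon^2}\Big)^n\leq C\beta(3\epsilon)^n .
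\]
In two dimensions, the Caccioppoli inequality bounds $\|\nabla(v-\operatorname{Re}G)\|_{B_r}$ by a constant times the left side. This is the stated estimate.
\end{IEEEproof}

\end{document}
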